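\documentclass[notitlepage]{article}
\usepackage{amsmath,amssymb}

\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\sgrad}{\mathrm{sgrad\;}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}

\begin{document}

\pagestyle{plain}

\title{Integrable Geodesic Flows, Universal Covers and Betti Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Taimanov's conjecture in the analytic class, for arbitrary fundamental
group: if the geodesic flow on a closed $n$--manifold is analytically integrable,
in the commutative or non-commutative sense, then its Betti numbers do not exceed
those of the $n$--torus. Equality in one intermediate degree forces the manifold
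to be diffeomorphic to the standard torus. In particular, exotic tori carry no
such flows. If the invariant tori have dimension $r$, the total Betti number is
at most $(1+n/r)^r$. The main step is a proof, in all dimensions, of the
conjecture of Paternain and Petean on universal covers of manifolds with zero
topological entropy, for fundamental groups that are not of intermediate growth.
\end{abstract}

{\small
\centerline{{\bf Key words:} integrable geodesic flows, non-commutative integrability,}
\centerline{topological entropy, loop spaces, exotic tori}
}

\setcounter{section}{-1}
\section{Introduction}

This paper is concerned with the question of which closed manifolds carry a
Riemannian metric whose geodesic flow is integrable by real analytic functions.

Let $Q$ be a closed connected Riemannian manifold of dimension $n\ge 2$, and let
$H=\frac12|p|^2$ be the Hamiltonian of its geodesic flow on $T^*Q$. We work with
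the non-commutative integrability of Mishchenko and Fomenko, in the form used by
Bolsinov and Jovanovi\'c [3].

\begin{definition}{\rm
Let $Q$ and its metric be real analytic. The geodesic flow is {\it analytically
integrable with index $r$} if on some layer $\{a<H<b\}$ it has real analytic first
integrals $f_1=H,f_2,\dots,f_l$, where $l=2n-r$, with the following properties:

(i) their differentials are independent at some point;

(ii) every bracket $\{f_i,f_j\}$ is functionally dependent on $f_1,\dots,f_l$;

(iii) the matrix $(\{f_i,f_j\})$ has corank $r$ at a general point.}
\end{definition}

In the language of [3], the $f_i$ generate a complete algebra of differential
index $r$. Almost all trajectories then lie on isotropic $r$--dimensional tori.
We have $1\le r\le n$, and $r=n$ is Liouville integrability. The property passes to
finite covers. It is proved in [3] that all compact homogeneous spaces and the
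bi-quotients $K\backslash G/H$ of compact Lie groups have such flows.

The first obstruction is due to Kozlov [13], who excluded surfaces of negative Euler
characteristic. Taimanov [23] showed that analytic Liouville integrability forces
$\pi_1(Q)$ to be virtually abelian. He conjectured that the torus has the largest
Betti numbers among manifolds with integrable geodesic flows:
$$
b_j(Q)\le \binom nj,\qquad j=0,\dots,n.
\leqno(0.1)$$
The conjecture is recorded for smooth integrals in [4]. Paternain proposed to approach it through topological
entropy. A simply connected manifold with zero entropy is rationally elliptic, and
this implies (0.1) (see [19]). Recently Chen and Jiang [5] and Liu, Liu and Zhang [14]
proved that analytic Liouville integrability implies zero entropy. Chen and Jiang
obtained a polynomial bound for the number of geodesics between two points and
deduced rational ellipticity in the simply connected case.

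When $\pi_1(Q)$ is infinite there is a further difficulty. The homology of the
universal cover $\tilde Q$ may be infinite-dimensional, and then the theory of elliptic
spaces does not apply. Paternain and Petean [20] conjectured that zero entropy
always forces $\tilde Q$ to have the rational homotopy type of a finite elliptic
complex. They proved this in dimensions four and five.

Our results are the following.

\begin{itemize}

\item The conjecture of Paternain and Petean holds in every dimension, provided
that $\pi_1(Q)$ is not of intermediate growth. Moreover, the homology of
$\tilde Q$ is then finite-dimensional over every field (section 2). No finitely
presented group of intermediate growth is known.

\item The inequalities (0.1) hold for these manifolds, and hence for all manifolds
with analytically integrable geodesic flows (section 3).

\item Topology bounds the index from below. Namely $k+q\le r$, where $k$ is the
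virtual rank of $\pi_1(Q)$ and $q$ is the total rank of the higher homotopy groups
of odd degree. Consequently $\sum b_j(Q)\le(1+n/r)^r$ (section 3).

\item For an analytically integrable flow, equality in (0.1) for one $j$ with
$0<j<n$ implies that $Q$ is diffeomorphic to the standard torus. So the existence of
such a flow depends on the smooth structure and not only on the homeomorphism
type (section 4).

\item The fundamental groups of manifolds with analytically integrable geodesic
flows are exactly the finitely generated virtually abelian groups (section 5).

\end{itemize}

Section 1 contains the geodesic count that we need. It is an adaptation of [5] to
non-commutative integrability.

These results stop short of a classification. We do not prove that a finite cover
of $Q$ splits off a torus factor (conjecture 5.1), and the conjecture of [20] remains
open for groups of intermediate growth. We also do not decide whether the
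non-commutative integrals of [3] can always be replaced by commuting analytic ones.

Throughout, $b_j$ is the rational Betti number and $T^r=\R^r/\Z^r$. The projection
$T^*Q\to Q$ is denoted by $\pi$, and $\sgrad f$ is the Hamiltonian vector field of $f$.
We write $N_T(x,y)$ for the number of geodesics from $x$ to $y$ of length at most $T$.
A simply connected space is {\it rationally elliptic} if its rational homology and
its rational homotopy both have finite total dimension.

\section{Counting geodesics on invariant tori}

Chen and Jiang [5] proved the bound $N_T\le C(1+T)^n$ for Liouville integrable
flows. We follow their method. The only change is that the commuting vector fields
on the tori now come from the kernel of the matrix of brackets, and this lowers the
exponent to $r$.

``Subanalytic'' will mean globally subanalytic, and ``definable'' will mean definable
in the o-minimal structure $\R_{\rm an,exp}$ [8]. Subanalytic sets are definable. We
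use three facts.

(T1) For a continuous subanalytic map, the image is a finite union of cells over each
of which the map is subanalytically a product (Hardt's theorem, see [7]).

(T2) If $a(p,s)$ is subanalytic and is integrable in $s\in\R$ for each $p$, then
$\int a(p,s)\,ds$ is a definable function of $p$ (Cluckers and Miller [6]).

(T3) The members of a definable family of sets have a uniformly bounded number of
connected components [7].

Let the geodesic flow be analytically integrable with index $r$. Choose an energy level
$S$ containing a point where the integrals are independent. After a constant change of
time the flow on $S$ is the unit speed geodesic flow. Put
$f=(f_2,\dots,f_l):S\to\R^{l-1}$. By the non-commutative integration theorem (theorem 1.1 of [3]),
each component $L$ of a regular fibre of $f$ is an invariant isotropic $r$--torus. The
matrix of brackets is constant on $L$. The vector fields
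$$
X_v=\sum v_i\,\sgrad f_i,\qquad v\in\ker(\{f_i,f_j\}),
$$
commute on $L$ and span its tangent spaces.

Let $\alpha$ be the $\R^l$--valued $1$--form on $L$ defined by $\alpha(X_v)=v$. It is
closed, and its primitive is injective on the universal cover of $L$. Also
$\alpha(\sgrad H)=e_1$, the first basis vector. Since $\alpha$ is obtained by linear algebra from analytic
data, it depends subanalytically on the point of $S$.

\begin{lemma}
There are finitely many subanalytic homeomorphisms
$\tau:B\times T^r\to U\subset S$ with disjoint images, where each $B$ is an open cell
in $\R^{l-1}$ and each $\tau(b,T^r)$ is a component of a regular fibre. The complement
$\Sigma$ of their images is invariant and has dimension at most $2n-2$.
\end{lemma}

{\it Proof.}
The level $S$ is connected, so the critical set $Z$ of $f$ has dimension at most $2n-2$.
The set $f(Z)$ is subanalytic and of measure zero, so its dimension is at most $l-2$.
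Apply (T1) over $f(S)\setminus f(Z)$ and keep the open cells. Over each of them the
model fibre is a finite union of analytic tori, and this gives the maps $\tau$. Outside
$Z$, the set $\Sigma$ lies over a set of dimension at most $l-2$ and has $r$--dimensional
fibres. Hence $\dim\Sigma\le l-2+r=2n-2$.
q.e.d.

\begin{theorem}
Let the geodesic flow on $Q$ be analytically integrable with index $r$.

(i) There is a constant $C$ such that for almost all $(x,y)\in Q\times Q$ and all $T>0$
$$
N_T(x,y)\le C(1+T)^r.
\leqno(1.1)$$

(ii) There is an invariant isotropic $r$--torus $L\subset T^*Q$ such that the image of
$\pi_1(L)$ has finite index in $\pi_1(Q)$.
\end{theorem}

{\it Proof.}
The pairs $(x,y)$ joined by a trajectory in $\Sigma$ form a set of measure zero, because
$\dim(\Sigma\times\R)<2n$. The conjugate pairs also have measure zero. Fix a pair outside
both sets. Then $N_T(x,y)$ is finite, and every geodesic from $x$ to $y$ lies in one of
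the families $U$. We treat one family, and regard $\tau$ as a map on $B\times\R^r$
that is periodic in the second variable.

A geodesic of length $s$ in $U$ lifts to a path in $B\times\R^r$ from $(b,u)$ to
$(b,v+\kappa)$, with $u,v\in[0,1)^r$ and $\kappa\in\Z^r$. We call $\kappa$ its {\it label}.

First we bound the labels. The flow is analytic, hence subanalytic for times in $[0,1]$.
Consider the set of times in $[0,1]$ at which a given angular coordinate of a trajectory
vanishes in $\R/\Z$. By (T3) it has a bounded number of components. The lifted coordinate
takes one integer value on each component, so it changes by a bounded amount in unit time.
Thus $|\kappa|\le C_0(1+s)$, and geodesics of length at most $T$ have $O((1+T)^r)$ labels.

Next we bound the number of geodesics with a given label. For $u\in[0,1]^r$ let $A(b,u)$
be the integral of $\alpha$ along the path $t\mapsto\tau(b,tu)$, $0\le t\le 1$. This path
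is subanalytic, so it is piecewise $C^1$ and has finite length. By (T2), $A$ is definable.
Let $P(b)$ be the matrix whose columns are the values of $A(b,\cdot)$ on the basis of $\Z^r$.
By the properties of $\alpha$, the geodesics with label $\kappa$ correspond bijectively to
the solutions $(b,u,v,s)$ of
$$
\pi\tau(b,u)=x,\qquad \pi\tau(b,v)=y,\qquad A(b,v)-A(b,u)+P(b)\kappa=se_1,
$$
with $u,v\in[0,1)^r$ and $0<s\le T$. If $\kappa$ is allowed to be real, these solution
sets form one definable family with parameters $(x,y,T,\kappa)$. For our values of the
parameters they are finite, so by (T3) their cardinality is uniformly bounded. This proves (i).

For (ii), lift $\pi\tau$ to a map $\phi:B\times\R^r\to\tilde Q$. It is equivariant with
respect to a homomorphism $\iota:\Z^r\to\pi_1(Q)$, which is the map induced by any torus of
the family. The subset of $B\times[0,1]^r$ that projects to $x$ has finitely many components,
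and $\phi$ is constant on each of them. The same holds for $y$. Fix lifts of $x$ and $y$, and so
identify the homotopy classes of paths from $x$ to $y$ with elements of $\pi_1(Q)$. Then the
classes of the geodesics in $U$ lie in finitely many sets $g\,\iota(\Z^r)\,g'$.

Every class contains a geodesic. So $\pi_1(Q)$ is covered by finitely many cosets of conjugates of
the subgroups $\iota(\Z^r)$. By B.~H.~Neumann's lemma [18], one of these subgroups has finite index.
q.e.d.

\medskip

For $r=n$, part (ii) is Taimanov's theorem [23]. Ma\~n\'e's formula [15] states that
$$
h_{\rm top}=\lim_{T\to\infty}\frac1T\log\int_{Q\times Q}N_T(x,y)\,dx\,dy
\leqno(1.2)$$
for every smooth metric. Hence, in the situation of theorem 1.1, the entropy is zero and
$\pi_1(Q)$ is virtually abelian.

\section{Zero entropy and the universal cover}

In this section the metric is only assumed to be $C^\infty$--smooth. Fix a field $\F$,
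and let $\Omega Q$ be the space of piecewise smooth loops at a base point. The Pontryagin
algebra ${\mathcal A}=H_*(\Omega Q;\F)$ decomposes according to the components of $\Omega Q$:
$$
{\mathcal A}=\bigoplus_{g\in\pi_1(Q)}R\cdot g,\qquad R=H_*(\Omega\tilde Q;\F).
$$
Let ${\mathcal A}_T$ be the subspace of classes carried by loops of length at most $T$.
Every class lies in some ${\mathcal A}_T$, and
${\mathcal A}_T\cdot{\mathcal A}_{T'}\subset{\mathcal A}_{T+T'}$. Attaching fixed short paths
at both ends turns loops into paths from $x$ to $y$. So for non-conjugate $x,y$ the Morse
inequalities (see [19]) give
$$
\dim{\mathcal A}_T\le N_{T+c}(x,y),\qquad c=2\,{\rm diam}\,Q+1.
\leqno(2.1)$$
By (1.2), zero entropy implies that $\dim{\mathcal A}_T$ grows subexponentially.

Usually one applies (2.1) to $\pi_1(Q)$ and to $R$ separately. We shall use words that
involve both. The idea comes from Milnor's lemma [16] that in a group of subexponential
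growth the conjugates $g^iag^{-i}$ generate a finitely generated subgroup.

Let $\sigma:R_j\to H_{j+1}(\tilde Q;\F)$, $j\ge1$, be the homology suspension. It
intertwines conjugation by $g\in\pi_1(Q)$ with the action of the deck transformation $g$.

\begin{lemma}
Suppose that the entropy is zero. Then for every $a\in R_j$ and $g\in\pi_1(Q)$ the vectors
$g^i\sigma(a)$, $i\in\Z$, span a finite-dimensional space.
\end{lemma}

{\it Proof.}
Suppose not. Since $g$ acts invertibly, the vectors $g^i\sigma(a)$, $i\ge0$, are then
linearly independent. Put $a_i=g^iag^{-i}\in R_j$. Fix $N$, and choose classes
$\psi_0,\dots,\psi_{N-1}\in H^{j+1}(\tilde Q;\F)$ dual to $\sigma(a_0),\dots,\sigma(a_{N-1})$.
Their suspensions $\varphi_i\in H^j(\Omega\tilde Q;\F)$ satisfy
$\langle\varphi_i,a_{i'}\rangle=\delta_{ii'}$. They are primitive, that is, the loop
multiplication pulls $\varphi_i$ back to $\varphi_i\otimes1+1\otimes\varphi_i$.

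For $I=\{i_1<\dots<i_s\}\subset\{0,\dots,N-1\}$ let $a_I=a_{i_1}\cdots a_{i_s}$ be the Pontryagin product and
$\varphi_I=\varphi_{i_1}\cdots\varphi_{i_s}$ the cup product. Let $|J|=|I|=s$. The $s$--fold
multiplication pulls $\varphi_J$ back to a sum over all ways of placing its $s$ factors in
$s$ slots. For reasons of degree, only the terms with one factor in each slot can be non-zero
on $a_{i_1}\times\dots\times a_{i_s}$. Therefore
$$
\langle\varphi_J,a_I\rangle=\pm\delta_{IJ}.
$$
Subsets of different sizes give classes of different degrees. So the $2^N$ classes $a_I$ are
linearly independent.

Let $\varepsilon_i=1$ for $i\in I$ and $\varepsilon_i=0$ otherwise. Then
$$
a_I\,g^N=a^{\varepsilon_0}g\,a^{\varepsilon_1}g\cdots a^{\varepsilon_{N-1}}g.
$$
If $a,g\in{\mathcal A}_{T_0}$, all these classes lie in ${\mathcal A}_{2NT_0}$. Thus
$\dim{\mathcal A}_{2NT_0}\ge2^N$ for every $N$, which is a contradiction.
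q.e.d.

\begin{theorem}
Let the geodesic flow on $Q$ have zero topological entropy, and suppose that $\pi_1(Q)$ is
not of intermediate growth. Then $\pi_1(Q)$ is virtually nilpotent. If $k$ is its Hirsch
length, then:

(i) for every field $\F$ the homology $H_*(\tilde Q;\F)$ is finite-dimensional, and its top
non-zero degree is $n-k$;

(ii) $\tilde Q$ has the rational homotopy type of a finite rationally elliptic complex;

(iii) $k\le n$, with equality if and only if $Q$ is aspherical.
\end{theorem}

{\it Proof.}
The part of (2.1) in degree zero shows that $\pi_1(Q)$ has subexponential growth. So it has
polynomial growth and is virtually nilpotent by Gromov's theorem [12]. Finite covers have the
same entropy and the same universal cover. We may therefore assume that $Q$ is orientable and that
$\Gamma=\pi_1(Q)$ is torsion-free nilpotent. Then there are $g_1,\dots,g_k\in\Gamma$ such that
every element has the form $g_1^{e_1}\cdots g_k^{e_k}$. The ring $\F[\Gamma]$ is Noetherian (P.~Hall), so each
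$H_i(\tilde Q;\F)$ is a finitely generated $\F[\Gamma]$--module, and so is each of its submodules.

We prove finite-dimensionality by induction on the degree. It is clear in degrees $0$ and $1$.
Let $j\ge1$, and assume that $H_i(\tilde Q;\F)$ is finite-dimensional for $i\le j$. The Serre
spectral sequence of the path fibration of $\tilde Q$ shows that $R_i$ is finite-dimensional for
$i<j$. The image $W=\sigma(R_j)$ is the space of transgressive elements of
$H_{j+1}(\tilde Q;\F)$. It is cut out by the successive differentials
$$
d^s:E^s_{j+1,0}\to E^s_{j+1-s,\,s-1},\qquad 2\le s\le j,
$$
whose targets are finite-dimensional. Hence $W$ has finite codimension.

The space $W$ is a submodule. Apply lemma 2.1 successively to $g_k,g_{k-1},\dots,g_1$. It follows that
the $\Gamma$--orbit of any element of $W$ spans a finite-dimensional space. Since $W$ is finitely
generated, it is finite-dimensional, and so is $H_{j+1}(\tilde Q;\F)$. This completes the induction.

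Let $m$ be the top degree with $V=H_m(\tilde Q;\F)\ne0$. For a finite-dimensional $\Gamma$--module $M$
we have the spectral sequence
$$
E^2_{s,t}=H_s(\Gamma;H_t(\tilde Q;\F)\otimes M)\ \Longrightarrow\ H_{s+t}(Q;M).
\leqno(2.2)$$
The group $\Gamma$ is the fundamental group of an orientable $k$--dimensional nilmanifold, so the terms
vanish for $s>k$ or $t>m$. Taking $M=\F$ and using $H_n(Q;\F)\ne0$, we get $n\le k+m$. For $M=V^*$,
Poincar\'e duality gives $E^2_{k,m}=(V\otimes V^*)^\Gamma\ne0$. This corner term survives, so $k+m\le n$.
This proves (i).

If $k=n$, then $\tilde Q$ is acyclic over $\Q$ and over every $\F_p$. So it is acyclic over $\Z$ and,
being simply connected, it is contractible. Conversely, if $\tilde Q$ is contractible then $m=0$. This proves (iii).

By (i) and the rational Hurewicz theorem, we can attach finitely many cells, one dimension at a time,
to obtain a finite simply connected complex $K$ and a rational equivalence $K\to\tilde Q$. Suppose that $K$
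is not rationally elliptic. Then $\sum_{i\le j}\dim H_i(\Omega K;\Q)$ grows exponentially in $j$
(see [9, \S33]), and $H_*(\Omega K;\Q)$ injects into $H_*(\Omega Q;\Q)$. Paternain and Petean [20] proved
the following: if a finite simply connected complex maps to $Q$ so that the rank of the induced map on loop space
homology grows exponentially, then every metric on $Q$ has positive entropy. This contradiction proves (ii).
q.e.d.

\section{Betti numbers and the index}

We recall what we need about a rationally elliptic space $X$ whose top homological degree is $m$.
Let $2a_1\ge\dots\ge2a_p$ be the degrees of a basis of $\pi_{\rm even}(X)\otimes\Q$, and let
$2c_1-1\ge\dots\ge2c_q-1$ be the degrees of a basis of $\pi_{\rm odd}(X)\otimes\Q$. By the results of Friedlander
and Halperin ([11], see also [9, \S32]), we have $p\le q$, $c_i\ge2a_i$ for $i\le p$, and
$$
m=\sum_{i=1}^q(2c_i-1)-\sum_{i=1}^p(2a_i-1),\qquad
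\sum_jb_j(X)\le\frac{\prod_{i=1}^q2c_i}{\prod_{i=1}^p2a_i}.
\leqno(3.1)$$
Moreover $b_0(X)=b_m(X)=1$, and Pavlov [21] proved that
$$
b_i(X)\le\frac12\binom mi,\qquad 0<i<m.
\leqno(3.2)$$

\begin{theorem}
Let $Q$ satisfy the assumptions of theorem 2.1. In particular, $Q$ may be any manifold with an analytically
integrable geodesic flow. Then $b_j(Q)\le\binom nj$ for all $j$. If $Q$ is not aspherical, the inequality is
strict for all $0<j<n$.
\end{theorem}

{\it Proof.}
Betti numbers do not decrease in finite covers, so let $\Gamma=\pi_1(Q)$ be torsion-free nilpotent of Hirsch
length $k$. Such a group is an iterated extension of $k$ infinite cyclic groups. By induction on $k$, the Wang sequence gives
$\dim H_s(\Gamma;V)\le\binom ks\dim V$ for every finite-dimensional module $V$. Put $m=n-k$. From (2.2), theorem 2.1
and (3.2) we obtain
$$
b_j(Q)\le\sum_i\binom k{j-i}\,b_i(\tilde Q)\le\sum_i\binom k{j-i}\binom mi=\binom nj.
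\leqno(3.3)$$
If $Q$ is not aspherical then $m>0$. In fact $m\ge2$, because $\tilde Q$ is simply connected. For $0<j<n$ take
$i=\min(j,m-1)$. Then $0<i<m$ and $0\le j-i\le k$, so by (3.2) the second inequality in (3.3) is strict in this term.
q.e.d.

\medskip

The exponent in (1.1) contains more information than the vanishing of the entropy. Frauenfelder, Labrousse and
Schlenk [10] bounded such polynomial exponents from below by the growth of the fundamental group and of the loop space homology.
Combining the same idea with theorem 2.1, we can limit the degree of superintegrability of a geodesic flow.

\begin{theorem}
Let the geodesic flow on $Q$ be analytically integrable with index $r$. Let $k$ be the rank of an abelian subgroup of finite
index in $\pi_1(Q)$, and let $q=\dim\pi_{\rm odd}(\tilde Q)\otimes\Q$. Then
$$
k+q\le r\qquad\mbox{and}\qquad\sum_jb_j(Q)\le\Big(1+\frac nr\Big)^r.
$$
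\end{theorem}

{\it Proof.}
We may assume that $\pi_1(Q)=\Z^k$, with basis $g_1,\dots,g_k$. Take $\F=\Q$. By theorem 2.1, $q$ is finite. By the theorem of
Milnor and Moore [17], $R$ is the enveloping algebra of the graded Lie algebra $\pi_*(\Omega\tilde Q)\otimes\Q$. Let
$y_1,\dots,y_q$ be a homogeneous basis of its even part, which is $\pi_{\rm odd}(\tilde Q)\otimes\Q$ shifted by one degree. By the
Poincar\'e--Birkhoff--Witt theorem, the monomials
$$
y_1^{d_1}\cdots y_q^{d_q}\,g_1^{e_1}\cdots g_k^{e_k},\qquad d_i,e_i\ge0,
$$
are linearly independent in $\mathcal A$. Those of total degree at most $N$ lie in ${\mathcal A}_{NT_0}$, for a constant $T_0$.
Hence $\dim{\mathcal A}_T\ge c_0T^{k+q}$ for large $T$, with $c_0>0$. Comparing this with (2.1) and (1.1), we get $k+q\le r$.

Now apply (3.1) to $X=\tilde Q$, for which $m=n-k$. Put $m_i=2(c_i-a_i)$ for $i\le p$ and $m_i=2c_i-1$ for $i>p$. Then $m_i\ge0$ and
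$\sum m_i=m$. Also $c_i/a_i\le1+m_i$ for $i\le p$, and $2c_i=1+m_i$ for $i>p$. Summing the first inequality of (3.3) over $j$ and using the
inequality between the arithmetic and geometric means, we obtain
$$
\sum_jb_j(Q)\le2^k\prod_{i=1}^q(1+m_i)\le\Big(1+\frac n{k+q}\Big)^{k+q}.
$$
The function $(1+n/t)^t$ increases with $t$, and the theorem follows.
q.e.d.

\begin{remark}{\rm
The bound $k+q\le r$ is sharp. For a bi-invariant metric on a compact connected Lie group, the left-invariant and right-invariant
integrals form a complete algebra whose index is the rank of the group (see [3]), and $k+q$ also equals the rank. Thus no analytic metric
on a compact Lie group has an analytically integrable flow with tori of smaller dimension than those of the bi-invariant metric.
The second bound is attained by flat tori.}
\end{remark}

\section{The standard torus and exotic tori}

We shall use the multidimensional Birkhoff theorem. Arnaud [2] proved it for Lagrangian submanifolds that are Hamiltonian isotopic to the zero
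section. Amorim, Oh and Oliveira dos Santos [1] removed this assumption. Their result implies the following: {\it if $Q$ is closed and orientable, then
a closed connected exact Lagrangian submanifold of $T^*Q$ that is invariant under the flow of a Tonelli Hamiltonian is a Lipschitz graph over $Q$.}

\begin{lemma}
Let $Q$ be orientable with $\pi_1(Q)=\Z^n$, and let its geodesic flow be analytically integrable. Then $Q$ is diffeomorphic to $T^n$.
\end{lemma}

{\it Proof.}
Let $L$ be the torus of theorem 1.1(ii). The image of $\pi_1(L)=\Z^r$ has finite index in $\Z^n$, and $r\le n$. Hence $r=n$, the torus $L$ is
Lagrangian, and $H^1(Q;\R)\to H^1(L;\R)$ is an isomorphism. So there is a closed $1$--form $\beta$ on $Q$ such that $p\,dx-\pi^*\beta$ is exact on $L$.

The translation $(x,p)\mapsto(x,p-\beta(x))$ is symplectic. It maps $L$ onto an exact Lagrangian torus that is invariant under the Tonelli Hamiltonian
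$H(x,p+\beta(x))$. Therefore $L$ is a Lipschitz graph. The Lipschitz condition shows that no non-zero tangent vector of the smooth manifold $L$ is vertical.
Thus $\pi:L\to Q$ is a diffeomorphism. By Liouville's theorem, $L$ is diffeomorphic to $T^n$.
q.e.d.

\begin{theorem}
Let the geodesic flow on $Q$ be analytically integrable.

(i) If $Q$ is aspherical, then a finite cover of $Q$ is diffeomorphic to $T^n$.

(ii) If $b_j(Q)=\binom nj$ for one $j$ with $0<j<n$, then $Q$ is diffeomorphic to $T^n$.
\end{theorem}

{\it Proof.}
If $Q$ is aspherical, then by theorems 1.1 and 2.1 it has an orientable finite cover with fundamental group $\Z^n$. Lemma 4.1 gives (i).

In case (ii), $Q$ is aspherical by theorem 3.1. So $\pi_1(Q)$ is torsion-free and contains $\Z^n$ with finite index, that is, it is a Bieberbach group.
Let $\Phi\subset GL(n,\Z)$ be its holonomy group. Then $H^j(Q;\R)$ is the space of $\Phi$--invariant vectors in $\Lambda^j(\R^n)^*$, so $\Phi$ acts
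trivially on $\Lambda^j\R^n$. In particular it preserves every $j$--plane. Since $0<j<n$, it preserves every line, and hence $\Phi\subset\{\pm I\}$.
An isometry with linear part $-I$ has order two, so $\Phi$ is trivial. Thus $Q$ is homotopy equivalent to $T^n$. In particular it is orientable,
and lemma 4.1 applies to $Q$ itself.
q.e.d.

\medskip

In every dimension $n\ge5$ there are smooth manifolds that are homeomorphic but not diffeomorphic to $T^n$ (see [24, \S15A]). Each of them has a compatible analytic
structure and carries analytic metrics.

\begin{corollary}
No metric on an exotic torus has an analytically integrable geodesic flow, in the commutative or in the non-commutative sense.
\end{corollary}

The obstructions of [5, 13, 20, 23] depend only on the homotopy type of $Q$, so they cannot give this corollary.

\section{Fundamental groups}

The restriction on the fundamental group given by theorem 1.1 is the only one.

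\begin{theorem}
A group is the fundamental group of a closed manifold with an analytically integrable geodesic flow if and only if it is finitely generated and virtually abelian.
In that case the flow can be chosen Liouville integrable, with integrals polynomial in the momenta.
\end{theorem}

{\it Proof.}
Necessity is theorem 1.1(ii). Conversely, let $\Z^k\subset\Gamma$ be a normal subgroup with finite quotient $\Phi$. Since $H^2(\Phi;\R^k)=0$, the action of $\Z^k$ on
$\R^k$ by translations extends to an affine action of $\Gamma$. It is isometric for a $\Phi$--invariant scalar product.

Next we use the standard free action of $\Phi$ on a product of spheres. For $g\in\Phi$, let the cyclic group $\langle g\rangle$ act faithfully on the round
$S^3\subset{\mathbb C}^2$ by scalars. Let $Y_g$ be the product of copies of $S^3$ indexed by $\Phi/\langle g\rangle$, with the induced action of $\Phi$. This action permutes the
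factors and multiplies them by scalars. If $g\ne1$, then $g$ has no fixed point on $Y_g$. So $\Phi$ acts freely on $Y=\prod_gY_g$, and
$$
Q=(\R^k\times Y)/\Gamma
$$
is a closed analytic Riemannian manifold with fundamental group $\Gamma$.

On $T^*(\R^k\times Y)$ take the $k$ linear momenta and, for each sphere, its kinetic energy and the momenta of the rotations of the two complex coordinates. These are $\dim Q$
independent commuting functions. The polynomial algebra they generate contains $H$, and $\Gamma$ acts on it through the finite group $\Phi$. The subalgebra of invariants has the same
transcendence degree, contains $H$ and descends to $T^*Q$.
q.e.d.

\medskip

In these examples a finite cover is the product of a torus and a simply connected manifold. Theorem 2.1 shows that in general the homology of $\tilde Q$ has the finiteness
and the top degree that such a product would have. It does not show that the twisting over the torus is trivial. By analogy with the splitting theorem of Cheeger and Gromoll (see [22]), we
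expect the following statement, which theorem 4.1 confirms for $k=n$.

\begin{conjecture}{\rm
If the geodesic flow on $Q$ is analytically integrable, then a finite cover of $Q$ is homotopy equivalent to $T^k\times Y$, where $Y$ is a closed simply connected rationally elliptic manifold.}
\end{conjecture}

\end{document}
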